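\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\def\Leb{\operatorname{Leb}}
\def\diam{\operatorname{diam}}
\def\Fol{\operatorname{Fol}}
\def\inte{\operatorname{int}}
\def\cQ{{\mathcal Q}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cW{{\mathcal W}}
\def\fB{{\mathfrak B}}
\def\fK{{\mathfrak K}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\vep{\varepsilon}
\def\vf{\varphi}

\title{Maximal measures of random dispersing billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By work of Baladi--Demers and Climenhaga--Day, a finite horizon Sinai billiard map has a unique measure of maximal entropy. We let the table change at every collision according to an arbitrary ergodic stationary process in a compact family. We prove that the resulting random billiard has a unique measure of maximal relative entropy, and that this measure has quenched exponential decay of correlations. Consecutive tables need not be close, and the scatterers need only be $C^2$.
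\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Since Sinai's work of 1970~\cite{Si}, dispersing billiards have been the basic model of hyperbolic dynamics with singularities. Their time dependent versions, in which the scatterers change between collisions, were taken up much later~\cite{DZ,SYZ,DL}.

Fix $\ell_1,\dots,\ell_d>0$ and $0<\kappa<1$. A \emph{table} consists of $d$ closed convex scatterers in $\mathbb T^2$, with $C^2$ boundaries parametrized by arclength $r\in\mathbb R/\ell_i\mathbb Z$ and curvature in $[\kappa,1/\kappa]$. In the lift to the plane, we require that distinct scatterers be at distance at least $\kappa$ and that every segment of length $1/\kappa$ meet a scatterer. We fix a set $\cQ$ of tables which is compact in the $C^2$ topology. The closures of the families in \cite[Section 2.1]{DL} are examples. The billiard maps $T_Q$, $Q\in\cQ$, act on the same space of collisions $(r,\vf)$, $|\vf|\le\pi/2$, and preserve the Liouville probability $\Leb=c\cos\vf\,dr\,d\vf$. We leave them undefined at grazing collisions.

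A \emph{random billiard} is given by an invertible ergodic transformation $\sigma$ of a standard probability space $(\Omega,\PP)$ and a measurable map $Q:\Omega\to\cQ$. For $\omega\in\Omega$ write
$$T_t=T_{Q(\sigma^t\omega)},\qquad T_{s,t}=T_{t-1}\circ\dots\circ T_s .$$
An \emph{invariant measure} is a measurable family of probabilities $\mu=(\mu_\omega)$ such that $T_0$ is defined $\mu_\omega$-almost everywhere and sends $\mu_\omega$ to $\mu_{\sigma\omega}$. Its \emph{relative entropy} is
$$h(\mu)=\sup_\xi\lim_{n\to\infty}\frac1n\int H_{\mu_\omega}\Big(\bigvee_{j<n}T_{0,j}^{-1}\xi\Big)\,d\PP(\omega),$$
where $\xi$ runs over finite partitions (see~\cite{KL}). We call $\mu$ \emph{maximal} if it maximizes $h(\mu)$.

For a single $C^3$ table, Baladi and Demers~\cite{BD} obtained a unique maximal measure under a condition of sparse recurrence to the singularities. Climenhaga and Day~\cite{CD} removed that condition; see also Carrand~\cite{Ca} for existence. Demers and Korepanov~\cite{DK} proved polynomial decay of correlations under a stronger form of sparse recurrence, and \cite[Section 8.1]{DL2} asks whether the rate is exponential for typical tables.

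For changing tables, the results we know concern the smooth measure. They require the tables to be close to each other from one step to the next~\cite{DZ,SYZ}, or to remain close to a fixed table during long blocks~\cite{DL}. The extension to other measures, including the maximal one, is left open in the introduction of~\cite{DL}. We settle the problem of the maximal measure for all random billiards.

\begin{main}\label{m.unique}
Every random billiard has exactly one maximal measure $\mu$.
\end{main}

\begin{main}\label{m.decay}
For every $0<\gamma\le1$ there are $\rho<1$ and an almost surely finite function $C(\omega)$ such that, for all $\phi,\psi\in C^\gamma$ and $n\ge1$,
$$\Big|\int(\phi\circ T_{0,n})\,\psi\,d\mu_\omega-\int\phi\,d\mu_{\sigma^n\omega}\int\psi\,d\mu_\omega\Big|\le C(\omega)\rho^n\|\phi\|_{C^\gamma}\|\psi\|_{C^\gamma}.$$
\end{main}

The process may be independent, Markov or quasi-periodic, for instance, and its jumps may be large. No recurrence or complexity condition is imposed. The case where $\Omega$ is a point covers the question of~\cite{DL2}. We do not claim that $C(\omega)$ is bounded. One step of the proof, however, is uniform over all sequences of tables. Call a path \emph{increasing} if $r$ and $\vf$ are weakly monotone along it in the same direction, and \emph{decreasing} if they are weakly monotone in opposite directions.

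\begin{main}\label{m.mix}
For every $\delta>0$ there is $N$ with the following property. Let $n\ge N$ and let $Q_0,\dots,Q_{n-1}\in\cQ$ be arbitrary. Let $W$ be an increasing path and $V$ a decreasing path, both in $\{r\neq0,\ |\vf|<\pi/2\}$ and of diameter at least $\delta$. Then some point of $W$ is sent to $V$ by $T_{0,n}$, along an orbit which avoids $r=0$.
\end{main}

\subsection{Sketch of proof}

Three tools used for one table are missing here. There is no single operator whose spectrum one could study. There is no mixing map to perturb. Finally, the usual linear bound on complexity rests on the continuity of the flow through a tangency, whereas a grazing trajectory and a neighbor which misses the scatterer now continue in different tables.

We rely on the order structure of the phase space. In Section~\ref{s.complexity} we use it to show that two kinds of exceptional itineraries grow with at most half of the entropy. In Section~\ref{s.count} this and Theorem~\ref{m.mix} show that the number of itineraries is almost multiplicative. Section~\ref{s.reference} constructs reference measures with constant Jacobian. Section~\ref{s.contraction} proves that the transfer operators contract, and deduces Theorems~\ref{m.unique} and~\ref{m.decay}. Theorem~\ref{m.mix} is proved in Section~\ref{s.mix}: its failure would produce a nontrivial invariant sequence of sets with bounded perimeter, which hyperbolicity rules out.

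Several ideas come from earlier work. Measures with constant Jacobian go back to Margulis~\cite{Ma}. Yang and Yang~\cite{YY} used them in place of distortion bounds to prove exponential mixing for $C^1$ maps. The passage from long and short pieces to supermultiplicativity follows~\cite{BD}; compare~\cite{CT}. Slow growth of constraints or forbidden words was exploited in~\cite{Bu,Pa}, and atomic norms for transfer operators in~\cite{AS}. The uniqueness argument is Ledrappier's for $g$-measures~\cite{Le}. The estimates on short leaves in Section~\ref{s.mix} are those of Sinai's proof of local ergodicity (see~\cite{LW}).

\section{Preliminaries}

\subsection{Hyperbolicity and singularities}\label{ss.hyp}

Call the point $r=0$ of each scatterer its \emph{mark}. We cut the phase space there and let $M$ be the disjoint union of the rectangles $[0,\ell_i]\times[-\pi/2,\pi/2]$. Distances are taken in the maximum norm, and different rectangles are infinitely far apart.

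Let $U$ be the open set of $x\in\inte M$ whose trajectory first meets a scatterer transversally and not at a mark. From now on $T$ is restricted to $U$. With $I(r,\vf)=(r,-\vf)$, it is a $C^1$ diffeomorphism onto $U'=I(U)$, and $T^{-1}=ITI$. Thus every statement has a time reversed version. If $Q_i\to Q$, then each compact subset of $U_Q$ eventually lies in $U_{Q_i}$, and the maps converge uniformly on it.

Let $\tau$ be the free flight and $\cK,\cK'$ the curvatures at its ends. Then (see~\cite[Chapter 2]{CM})
\begin{equation}\label{e.DT}
DT=\frac{-1}{\cos\vf'}\begin{pmatrix}\tau\cK+\cos\vf&\tau\\ \tau\cK\cK'+\cK\cos\vf'+\cK'\cos\vf&\tau\cK'+\cos\vf'\end{pmatrix}.
\end{equation}
A curve is \emph{unstable} if its chords have slopes in $[\kappa,2/\kappa]$, and \emph{stable} if its image under $I$ is unstable. By \eqref{e.DT}, $T$ maps increasing paths in $U$ to unstable curves. For a vector $v$ with $dr\,d\vf\ge0$ we have
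$$\cos\vf'\,|dr'|\ge(\kappa^2+\cos\vf)|dr|+\kappa|d\vf|.$$
Put $\theta=(1+\kappa^2)^{-1}$. For $t>s$, the image of $v$ under $DT_{s,t}$ therefore satisfies
\begin{equation}\label{e.exp}
\cos\vf_t\,|dr_t|\ge c\,\theta^{-(t-s)}|v|.
\end{equation}
Hence there is $C_0\ge1$ such that every increasing path $\gamma$ in the domain of $T_{s,t}$ satisfies
\begin{equation}\label{e.diam}
\diam\gamma\le C_0\theta^{t-s}\diam T_{s,t}\gamma .
\end{equation}

Inside one rectangle, write $x\le y$ for the coordinatewise order. Say that $x$ is \emph{northwest} of $y$ if $Ix\le Iy$. An \emph{s-cell} is a connected open subset of $\inte M$ which contains the box spanned by any two of its points $x\le y$. Boxes have sides parallel to the axes. A \emph{u-cell} is the image of an s-cell under $I$. The horizontal and vertical sections of a cell are intervals.

\begin{proposition}\label{p.domains}
There is $L$, depending only on $\cQ$, such that:
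\begin{itemize}
\item[(a)] $M\setminus U$ is contained in the union of $\partial M$ and fewer than $L$ stable $C^1$ curves;
\item[(b)] $U$ has at most $L$ components. Each is an s-cell, its image is a u-cell, and $T$ extends continuously to its closure.
\end{itemize}
\end{proposition}

\begin{proof}
Work in the plane. Consider the rays which leave a scatterer $O$ and either touch another scatterer on a given side or pass through a given mark. They form a $C^1$ arc of slope $-(\cK+\cos\vf/l)$, where $l\ge\kappa$ is the distance to the point of contact. By the horizon bound only boundedly many arcs matter, which gives (a). Two such arcs meet at most twice. So their complement, which is dense in $U$, has boundedly many components.

Let $S$ be the set of points whose first contact is a tangency. It is closed in $\inte M$. Each point of $S$ is interior to a subarc contained in $S$, because missing the earlier scatterers is an open condition. So each point of $S$ lies on a stable curve in $S$ running from boundary to boundary. Consequently, if $x\le y$ lie in one component of $\inte M\setminus S$, their box misses $S$.

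On such a component the scatterer hit is constant, and the points hit lie in a proper closed arc of its boundary. By \eqref{e.DT} the position in this arc is monotone on the box. If $x$ and $y$ land on the same side of the mark, so does the whole box. Thus the components of $U$ are s-cells, and those of $U'=I(U)$ are u-cells. Finally, the entry point of a line into a strictly convex body is continuous on the closed set of lines meeting the body.
\end{proof}

By (a), $M\setminus U$ cuts an increasing path in $\inte M$ into at most $L$ pieces.

\subsection{Words and cells}

Fix $\omega$. The \emph{letters} at time $t$ are the components of the domain $U_t$ of $T_t$. A string $w=w_s\dots w_{t-1}$ is a \emph{word on $[s,t)$} if
$$F_w=\{x: T_{s,j}x\in w_j\text{ for }s\le j<t\}$$
is nonempty. We say that $w$ starts at $s$ and ends at $t$, and put $B_w=T_{s,t}F_w$. For a given interval the sets $F_w$ are pairwise disjoint, and so are the $B_w$. A concatenation $uv$ is a word exactly when $B_u\cap F_v\ne\emptyset$. We also allow the empty word.

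Let $Z_{s,t}$ be the number of words on $[s,t)$. Every word extends in both directions, so $Z$ increases with the interval. Also $Z_{s,t}\le Z_{s,k}Z_{k,t}$ and $Z_{s,s+1}\le L$. We number the letters using a fixed dense sequence in $M$. The set of words and the diameters of their cells are then measurable in $\omega$.

\begin{lemma}\label{l.cells}
\begin{itemize}
\item[(a)] For nonempty $w$, $F_w$ is an s-cell and $B_w$ is a u-cell.
\item[(b)] An s-cell of diameter $>\delta$ contains a decreasing path of diameter $>\delta$. The same holds for u-cells and increasing paths.
\item[(c)] If $u$ and $v$ have length $n$, then $\diam(B_u\cap F_v)\le C\theta^n$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) If $x\le y$ lie in a letter, $T$ maps their box into the box of $Ty\le Tx$. The box property follows by induction.

For connectedness, by induction it suffices to show that a u-cell and an s-cell have connected intersection. The projection of a cell to either axis is an open map with connected fibers. Applying this once in each direction shows that a cell meets any open box in a connected set. Now two points of the intersection span a box contained in one of the two cells. A slightly larger open box is still contained in that cell, and it meets the other cell in a connected set.

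(b) An s-cell is closed under the operation which takes the larger $r$ and the smaller $\vf$ of two points. Join two points at distance $>\delta$ by a path in the cell. Replace $r$ by its running maximum and $\vf$ by its running minimum. For one of the two orientations this gives the required path.

(c) The segment between two points of $B_u\cap F_v$ is either increasing and in $F_v$, or decreasing and in $B_u$. Apply \eqref{e.diam} or its time reversal.
\end{proof}

By Kingman's theorem, $\frac1n\log Z_{0,n}$ and $\frac1n\log Z_{-n,0}$ converge almost surely and in $L^1$ to the same constant $h$. By (c), $Z_{-n,n}\ge c\theta^{-2n}$, so $h>0$.

\subsection{Estimates along an orbit of $\sigma$}

An error $o(\ell)$ will be a quantity which depends only on $\omega$ and $\ell$, and is almost surely negligible compared with $\ell$.

\begin{lemma}\label{l.erg}
\begin{itemize}
\item[(a)] If $g$ is finite and measurable and $g\circ\sigma-g$ is bounded above, then $\EE(g\circ\sigma-g)=0$ and $g(\sigma^n\omega)=o(|n|)$.
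\item[(b)] Let $a_{s,t}$ be stationary and subadditive, with $a_{0,1}$ bounded above and $\inf_n\frac1n\EE a_{0,n}\le\alpha$. Then $a_{s,t}\le\alpha(t-s)+o(\ell)$ for $-\ell\le s\le t\le\ell$.
\end{itemize}
\end{lemma}

\begin{proof}
In (a) the Birkhoff averages tend to $0$ in probability, so their almost sure limit is $0$. For (b), cut $[s,t)$ into blocks of length $n$ and average over the $n$ offsets. This gives $a_{s,t}\le Cn+\frac1n\sum_{j=s}^{t-n}a_{j,j+n}$. Truncate $a_{0,n}$ from below and apply Birkhoff's theorem in both time directions.
\end{proof}

\section{Complexity at half the entropy}\label{s.complexity}

The lemmas of this section hold for every sequence of tables.

\begin{lemma}\label{l.order}
Let $B,\tilde B$ be disjoint u-cells. If a point of $B$ is northwest of a point of $\tilde B$, then no point of $\tilde B$ is northwest of a point of $B$.
\end{lemma}

\begin{proof}
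Let $J,\tilde J$ be the projections to the $r$-axis. If they are disjoint the claim is clear. Otherwise one cell lies above the other over all of $J\cap\tilde J$. The sections of $B$ are intervals $(b^-(r),b^+(r))$, and the box property makes $b^\pm$ nondecreasing. The same holds for $\tilde B$.

Let $x\in B$ be northwest of $z\in\tilde B$, and choose $r_*\in J\cap\tilde J\cap[r(x),r(z)]$. If $B$ were below $\tilde B$, we would get
$$\vf(x)<b^+(r_*)\le\tilde b^-(r_*)<\vf(z),$$
which is false. So $B$ is above $\tilde B$. The reverse relation would put $\tilde B$ above $B$.
\end{proof}

Let $p$ be a word ending at $s$. An \emph{exit} of $p$ is a word $wa$ starting at $s$, with last letter $a$, such that $pw$ is a word and $pwa$ is not.

\begin{lemma}\label{l.exits}
For $s<k<t-1$, the word $p$ has at most $2LZ_{s,k}+2Z_{k,t}$ exits on $[s,t)$.
\end{lemma}

\begin{proof}
Write the exit as $uva$ with $u$ on $[s,k)$. Then $F_v$ meets $B_{pu}$, while $F_{va}$ meets $B_u$ and misses $B_{pu}$.

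Suppose that some $z\in F_{va}$ is $\ge$ all points of $B_{pu}$. The corner $(\sup r,\sup\vf)$ of $B_{pu}$ lies between a point of $F_v\cap B_{pu}$ and $z$, so it belongs to $F_v$. Hence $u$ determines $v$. The case of $\le$ is the same. These two cases give at most $2LZ_{s,k}$ exits.

Otherwise, since $B_{pu}$ is open and connected, every $z\in F_{va}$ is strictly northwest or strictly southeast of some point of $B_{pu}$. These are open conditions on $z$. They exclude each other, because together they imply $z\in B_{pu}$. So one of them holds on all of the connected set $F_{va}$.

Suppose the first holds, with the same $va$, for two words $u\neq\tilde u$. Then a point of $F_{va}\cap B_u$ is northwest of a point of $B_{\tilde u}$, and vice versa. This contradicts Lemma~\ref{l.order}. So $va$ determines $u$ in each of the two remaining cases.
\end{proof}

Let $e_{s,t}$ be the largest number of exits on $[s,t)$ of any word. Taking $k$ in the middle and using Lemma~\ref{l.erg}, we get for fixed $s$
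\begin{equation}\label{e.exits}
e_{s,s+j}\le e^{hj/2+o(j)} .
\end{equation}

Let $\Delta_{s,t}(\delta)$ be the largest number of sets $\overline{F_w}$, or of sets $\overline{B_w}$, with $w$ on $[s,t)$, that a set of diameter $\le\delta$ can meet.

\begin{lemma}\label{l.mult}
Let $s<k<t$. If $\delta$ is small enough, depending on $\omega,s,t$, then $\Delta_{s,t}(\delta)\le2Z_{s,k}+2Z_{k,t}$.
\end{lemma}

\begin{proof}
By compactness and time reversal, it suffices to count the words $uv$, split at $k$, for which $\overline{F_{uv}}$ contains a given point $x$. Let $y$ be the image of $x$ under the continuous extension of $T_{s,k}|F_u$. It depends only on $u$, and it lies in $\overline{B_u}\cap\overline{F_v}$.

Suppose $F_v$ contains a point $z$ strictly northeast of $y$. Then it contains the open box between $y$ and $z$. Two such boxes intersect, so $u$ determines $v$. The southwest case is the same.

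Otherwise $F_v$ lies in the open northwest or southeast quadrant at $y$, say the former. Then $y$ is the corner $(\sup r,\inf\vf)$ of $F_v$, so $v$ determines $y$. Since $B_u$ meets $F_v$, it contains an open box in that quadrant with a corner at $y$. So $v$ determines $u$.
\end{proof}

\section{Counting words}\label{s.count}

\subsection{Long words}

Fix $\beta\in(h/2,h)$. By Lemma~\ref{l.mult} and dominated convergence we can fix $n_0$, and then $\delta>0$, such that
\begin{equation}\label{e.delta}
\EE\log\Delta_{0,n_0}(\delta)<\beta n_0 .
\end{equation}
A word $w$ is \emph{right-long} if $\diam B_w>\delta$, and \emph{left-long} if $\diam F_w>\delta$. The empty word is both. Let $N=N(\delta)$ come from Theorem~\ref{m.mix}. That theorem and Lemma~\ref{l.cells}(b) give the following.

\begin{lemma}[Gluing]\label{l.glue}
Let $u$ be right-long and end at $j$. Let $v$ be left-long and start at $k\ge j+N$. Then $uzv$ is a word for some $z$.
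\end{lemma}

For a word $u$ ending at $s$, count the extensions $uw$ ending at $t$ which have no right-long prefix ending in $[s,t)$. Let $Y^+_{s,t}$ be the maximum of these counts and $1$. Define $Y^-_{s,t}$ by time reversal. Both are submultiplicative and at most $\Delta_{s,t}(\delta)$. By Lemma~\ref{l.erg}, for $-\ell\le s\le t\le\ell$,
\begin{equation}\label{e.upper}
Y^\pm_{s,t}\le e^{\beta(t-s)+o(\ell)},\qquad Z_{s,t}\le e^{h(t-s)+o(\ell)} .
\end{equation}

\begin{lemma}\label{l.long}
Let $-\ell\le j\le t\le\ell$, and let $u$ be right-long and end at $j$. Let $\cW$ be a set of at least $e^{h(t-j)-o(\ell)}$ extensions of $u$ ending at $t$. Then for some $k\in[j,t]$ the words of $\cW$ have at least $e^{h(t-j)-o(\ell)}$ distinct right-long prefixes ending at $k$. The time reversed statement also holds.
\end{lemma}

\begin{proof}
Let $n_k$ be the number of these prefixes. Sorting $\cW$ by the last right-long prefix gives
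\begin{equation}\label{e.last}
\#\cW\le n_t+\sum_{j\le k<t}n_kLY^+_{k+1,t}\le\sum_{k=j}^tn_ke^{\beta(t-k)+o(\ell)} .
\end{equation}
Since $n_k\le e^{h(k-j)+o(\ell)}$ and $\beta<h$, the largest term has $t-k=o(\ell)$. This $k$ works.
\end{proof}

We deduce that
\begin{equation}\label{e.Z}
\log Z_{s,t}=h(t-s)+o(\ell)\qquad(-\ell\le s\le t\le\ell).
\end{equation}
For $s\ge0$ the lower bound follows from $Z_{s,t}\ge Z_{0,t}/Z_{0,s}$, and the case $t\le0$ is symmetric. Monotonicity extends it to $t\le N$. For $s<0$ and $t>N$, apply Lemma~\ref{l.long} to all words on $[s,0)$, apply its reversal to all words on $[N,t)$, and glue.

\subsection{Almost multiplicativity}

\begin{proposition}\label{p.K}
The quantity
$$K_t=\sup_{s\le t\le n}\frac{Z_{s,t}Z_{t,n}}{Z_{s,n}}\ge1$$
is almost surely finite, and $K_t=e^{o(|t|)}$.
\end{proposition}

\begin{proof}
Let $j\le-N$, $k\ge N$ and $\ell=k-j$. Let $u$ be right-long and end at $j$, and let $v$ be left-long and start at $k$. We claim that $uzv$ is a word for at least $e^{h\ell-o(\ell)}$ words $z$.

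By \eqref{e.Z} and the reversal of Lemma~\ref{l.long}, there are that many left-long words on some $[j',k-N)$ with $j'\ge j+N$. Glue each of them to $u$. By Lemma~\ref{l.long}, the resulting words have $e^{h\ell-o(\ell)}$ right-long prefixes ending at a common time $\le k-N$. Gluing each prefix to $v$ proves the claim.

Now let $s\le-N$ and $n\ge N$. Let $R_j$ count the right-long words on $[s,j)$, and $R'_k$ the left-long words on $[k,n)$. The claim gives
$$R_jR'_k\le e^{-h(k-j)+o(k-j)}Z_{s,n}.$$
As in \eqref{e.last},
$$Z_{s,0}\le L^NZ_{s,-N}\le\sum_{j=s}^{-N}R_je^{\beta|j|+o(|j|)},\qquad Z_{0,n}\le\sum_{k=N}^nR'_ke^{\beta k+o(k)} .$$
Multiplying bounds $Z_{s,0}Z_{0,n}/Z_{s,n}$ by a convergent series which does not depend on $s$ or $n$. If $s>-N$ or $n<N$, the ratio is at most $L^N$. So $K_0<\infty$. Since $K_1\le LK_0$, Lemma~\ref{l.erg}(a) gives the last assertion.
\end{proof}

\section{Reference measures}\label{s.reference}

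\subsection{Construction}

Let $X_s$ be the compact space of sequences $(x_j)_{j\ge s}$ whose initial blocks are words, and let $[w]$ denote a cylinder. For $p$ ending at $s$, let $\Fol(p)\subset X_s$ be the set of sequences which can follow $p$. Its complement is the disjoint union of the cylinders of the exits of $p$.

Fix a typical $\omega$. Choose a sequence of $n\to\infty$ along which all the limits
\begin{equation}\label{e.m}
m_s[w]=\lim\frac{\#\{\text{words on $[s,n)$ beginning with }w\}}{Z_{0,n}}
\end{equation}
exist. They define measures $m_s$ on $X_s$. The masses $M_s$ are nonincreasing, and by Proposition~\ref{p.K}
\begin{equation}\label{e.mass}
M_0=1,\qquad M_s\le Z_{s,t}M_t\le K_tM_s\quad(s\le t).
\end{equation}
Moreover, for $w$ on $[s,t)$ and Borel $E\subset X_t$,
\begin{equation}\label{e.conf}
m_s\{wx:x\in E\cap\Fol(w)\}=m_t(E\cap\Fol(w)).
\end{equation}
It suffices to check this for $E=[v]$. Words beginning with $wv$ correspond to words which begin with $v$ and do not begin with an exit of $w$. The proportion of words on $[t,n)$ that begin with an exit on $[t,j)$ is at most $e_{t,j}K_j/Z_{t,j}$. This is summable in $j$ by \eqref{e.exits}, so we may pass to the limit.

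\subsection{Triviality of the tail}

Let $\Gamma_t\subset X_t$ consist of the sequences all of whose initial blocks are left-long. There are only finitely many connecting words, so Lemma~\ref{l.glue} gives
\begin{equation}\label{e.cover}
\Gamma_k\subset\bigcup_z\Fol(uz)\quad\text{if $u$ is right-long and ends at a time $\le k-N$.}
\end{equation}

\begin{proposition}\label{p.tail}
For almost every $\omega$ and every family satisfying \eqref{e.mass} and \eqref{e.conf}, each $m_s$ is trivial on the tail $\sigma$-algebra.
\end{proposition}

\begin{proof}
We take $s=0$ and begin with two estimates.

Suppose that no shift of $x\in X_t$ lies in $\Gamma_t,\dots,\Gamma_{t+g}$. Then for large $n$ none of its blocks on $[k,n)$, $t\le k\le t+g$, is left-long. Given the block on $[t+g,n)$, this leaves at most $Y^-_{t,t+g}$ choices for the earlier letters. So such $x$ have measure at most $Y^-_{t,t+g}M_{t+g}$. Therefore
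\begin{equation}\label{e.Gamma}
\sum_{k=t}^{t+g}m_k(\Gamma_k)\ge\frac{M_t}{2L^g}\qquad\text{whenever}\quad\frac{Y^-_{t,t+g}K_{t+g}}{Z_{t,t+g}}\le\frac12 .
\end{equation}
Similarly, for $t>g$, the $x\in X_0$ with no right-long prefix ending in $[t-g,t]$ have measure at most
\begin{equation}\label{e.short}
Z_{0,t-g}Y^+_{t-g,t}M_t\le K_{t-g}K_tY^+_{t-g,t}/Z_{t-g,t}.
\end{equation}
The ratio in the condition of \eqref{e.Gamma} and the right side of \eqref{e.short} are stationary in $t$, and tend to $0$ as $g\to\infty$. So for each $\eta>0$ there is $g$ with the following property. Almost surely, for infinitely many $t>0$, \eqref{e.short} is less than $\eta$ and \eqref{e.Gamma} applies at time $t+N$.

Let $A$ be a tail set with $2\eta<m_0(A)<1-2\eta$, and let $\vep>0$. Take a large $t$ as above. By martingale convergence there are right-long words $u,u'$, starting at $0$ and ending in $[t-g,t]$, with
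$$m_0([u]\setminus A)\le\vep m_0[u],\qquad m_0([u']\cap A)\le\vep m_0[u'].$$
Both cylinders have measure at most $L^{g+N}M_{t+N}$. For $k\ge t+N$, the set $A$ is the preimage of some $A'\subset X_k$. By \eqref{e.cover} and \eqref{e.conf},
$$m_k(\Gamma_k\setminus A')\le m_0([u]\setminus A),\qquad m_k(\Gamma_k\cap A')\le m_0([u']\cap A).$$
So $m_k(\Gamma_k)\le2\vep L^{g+N}M_{t+N}$. For small $\vep$ this contradicts \eqref{e.Gamma} at time $t+N$.
\end{proof}

If $m,m'$ are two such families, so is their average $\bar m$. By \eqref{e.conf} the density $dm_s/d\bar m_s$ is tail measurable, hence constant. So the probabilities $\nu_s=m_s/M_s$ are unique. The same is then true of
$$\lambda_s=M_s/M_{s+1}=\sum_a\nu_{s+1}(\Fol(a))\in[1,L].$$
Thus \eqref{e.m} converges along all $n$, and $\nu_s,\lambda_s$ are measurable functions of $\sigma^s\omega$. Now \eqref{e.mass} reads
\begin{equation}\label{e.lambda}
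\lambda_0\cdots\lambda_{n-1}\le Z_{0,n}\le K_n\,\lambda_0\cdots\lambda_{n-1},\qquad\text{so that}\quad\EE\log\lambda_0=h .
\end{equation}

\section{Contraction of the transfer operators}\label{s.contraction}

Define $\cL_{s,t}:L^1(\nu_s)\to L^1(\nu_t)$ by
$$\cL_{s,t}f(x)=\frac{M_t}{M_s}\sum_{w:\,wx\in X_s}f(wx).$$
By \eqref{e.conf} it is dual to the shift, so it preserves integrals and does not increase $L^1$ norms. Proposition~\ref{p.tail} and the reverse martingale theorem give
\begin{equation}\label{e.exact}
\|\cL_{0,t}f\|_{L^1}\to0\quad\text{as }t\to\infty,\quad\text{whenever }\nu_0(f)=0.
\end{equation}

\subsection{A norm}

An \emph{atom} at time $s$ is a function $e^{\beta|v|}1_{\Fol(p)\cap[v]}$, where $p$ ends at $s$, $v$ starts at $s$, and either may be empty. Let $\fB_s$ be the closed absolutely convex hull of the atoms in $L^1(\nu_s)$. Let $\fK_s\subset\fB_s$ be the corresponding hull of the functions $1_{\Fol(p)}$. Let $\|\cdot\|_s$ be the norm with unit ball $\fB_s$; it is lower semicontinuous in $L^1$. By \eqref{e.mass}, \eqref{e.Z} and Proposition~\ref{p.K},
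$$\|f\|_{L^1}\le H_s\|f\|_s,\qquad H_s:=\sup_{k\ge s}\frac{e^{\beta(k-s)}K_k}{Z_{s,k}}=e^{o(|s|)} .$$

\begin{lemma}\label{l.compact}
The sets $\fK_s$ and $\fB_s$ are compact in $L^1$, and
$$\chi_s(\eta):=\sup\{\|f\|_s: f\in\fK_s,\ \|f\|_{L^1}<\eta\}\to0\quad\text{as }\eta\to0 .$$
\end{lemma}

\begin{proof}
We have $1_{\Fol(p)}=1-\sum1_{[w]}$, summed over the exits of $p$. The exits longer than $J$ contribute at most $\sum_{j>J}e_{s,s+j}e^{-\beta j}$ in norm. This tends to $0$ by \eqref{e.exits}, since $\beta>h/2$. The truncated sums form a finite set. So $\fK_s$ is totally bounded for $\|\cdot\|_s$, and compact in $L^1$.

Suppose $f_i\in\fK_s$ tends to $0$ in $L^1$. Along any subsequence which is Cauchy for $\|\cdot\|_s$, semicontinuity gives $\|f_i\|_s\le\liminf_j\|f_i-f_j\|_s\to0$. This proves the claim on $\chi_s$.

Finally, the atoms with a given $v$ form a precompact set in $L^1$, and their $L^1$ norms tend to $0$ as $|v|\to\infty$. So $\fB_s$ is compact.
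\end{proof}

\begin{lemma}\label{l.LY}
Put $b_{s,t}=e^{\beta(t-s)}M_t/M_s$. Then
$$\cL_{s,t}\fB_s\subset H_sK_t\,\fK_t+b_{s,t}\,\fB_t .$$
The operator norm of $\cL_{s,t}$ is at most $H_sK_t$, and that of $\cL_{s,s+1}$ is at most $L$.
\end{lemma}

\begin{proof}
Take the atom given by $p$ and a word $v$ on $[s,k)$. If $k\ge t$, split $v=v'v''$ at $t$. The image is zero, or $b_{s,t}$ times the atom given by $pv'$ and $v''$. Here $b_{s,t}\le H_s$.

If $k<t$, the image is $e^{\beta(k-s)}(M_t/M_s)\sum_w1_{\Fol(pvw)}$, with at most $Z_{k,t}$ terms. By \eqref{e.mass} the coefficients add up to at most $e^{\beta(k-s)}(M_k/M_s)K_t\le H_sK_t$.

For $t=s+1$ the two cases give at most $e^\beta\le L$ and $L$, respectively. Now take closed hulls, using that $\fK_t$ is compact.
\end{proof}

Let $a_{s,t}\in[-\infty,\infty)$ be the logarithm of the norm of $\cL_{s,t}$ on functions of integral zero. It is stationary and subadditive. Both $a_{s,t}$ and $\chi_s$ are measurable in $\omega$: by semicontinuity, they can be computed from $L^1$ distances between countably many finite combinations of atoms with measurable coefficients.

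\begin{proposition}\label{p.contract}
There is $\alpha>0$ such that $a_{s,t}\le-\alpha(t-s)+o(\ell)$ for $-\ell\le s\le t\le\ell$.
\end{proposition}

\begin{proof}
By Egorov's theorem there is $G\subset\Omega$ of positive measure on which $H_0,K_0\le C$ and $\chi_0(\eta)\to0$ uniformly. Let $t_j$ be the return times of a typical $\omega\in G$ to $G$. Then $a_{0,t_j}\le2\log C$.

For $f\in\fB_0$ with $\nu_0(f)=0$, write $\cL_{0,t_j}f=C^2f'+b_{0,t_j}f''$ with $f'\in\fK_{t_j}$ and $f''\in\fB_{t_j}$. We have $b_{0,t_j}\to0$. The convergence in \eqref{e.exact} is uniform in $f$, because $\fB_0$ is compact. So $\|f'\|_{L^1}\to0$, and then $\|f'\|_{t_j}\to0$, uniformly in $f$. Hence $a_{0,t_j}\to-\infty$.

By Fatou's lemma, $\int_Ga_{0,t_j}\,d\PP<0$ for some $j$. Kingman's theorem for the first return map gives $\lim a_{0,t_j}/j<0$. Since $t_j/j\to1/\PP(G)$, the almost sure limit of $a_{0,n}/n$ is negative. Apply Lemma~\ref{l.erg}(b).
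\end{proof}

\subsection{The invariant measure}

Let $s\le k\le t$. Let $f$ be a function of the letters in $[s,k)$ and $g$ a function of the letters from $t$ on, with $|f|,|g|\le1$. Then $\cL_{s,k}f=(M_k/M_s)\sum_wf(w)1_{\Fol(w)}$ has norm at most $K_k$. Subtracting its integral and applying $\cL_{k,t}$ gives
$$|\nu_s(fg)-\nu_s(f)\nu_k(g)|\le2K_kH_te^{a_{k,t}} .$$
Taking $f=1$ shows that $\nu_s(g)$ converges as $s\to-\infty$. The limits define an equivariant family of probabilities $\hat\mu=\hat\mu_\omega$ on two-sided sequences. It satisfies
\begin{equation}\label{e.mixing}
|\hat\mu(fg)-\hat\mu(f)\hat\mu(g)|\le4K_kH_te^{a_{k,t}} .
\end{equation}
Since $\cL_{s,j}1\le K_j$, the marginal of $\hat\mu$ on $X_j$ is at most $K_j\nu_j$. In particular
\begin{equation}\label{e.gibbs}
\hat\mu[w]\le K_jM_k/M_j\qquad\text{for $w$ on $[j,k)$.}
\end{equation}
For a two-sided sequence $x$, let $u_n$ and $v_n$ be its blocks on $[-n,0)$ and $[0,n)$. By Lemma~\ref{l.cells}(c), the sets $\overline{B_{u_n}\cap F_{v_n}}$ shrink to a point $\pi(x)$. Put $\mu_\omega=\pi_*\hat\mu_\omega$.

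\begin{lemma}\label{l.null}
Almost surely, $\mu_\omega$ gives measure zero to every decreasing path $V\subset M$.
\end{lemma}

\begin{proof}
Take two points of $B_u$, with $u$ on $[-n,0)$. If their preimages under $T_{-1}$ are comparable for $\le$, the chord between the two points has slope in $[\kappa,2/\kappa]$. Otherwise the preimages are $C\theta^n$-close, by the time reversal of \eqref{e.diam}. The branches of $T_{-1}$ are uniformly continuous. So $\diam(\overline{B_u}\cap V)\to0$ as $n\to\infty$, uniformly in $u$.

Fix $k$. For large $n$, Lemma~\ref{l.mult}, \eqref{e.gibbs} and \eqref{e.mass} give
$$\mu_\omega(V)\le Z_{-n,0}(2Z_{0,k}+2Z_{k,2k})\frac{K_{-n}M_{2k}}{M_{-n}}\le K_{-n}K_0\,e^{-hk+o(k)} .$$
By recurrence $\liminf_nK_{-n}<\infty$. Let $k\to\infty$.
\end{proof}

The boundary of a letter is covered by finitely many decreasing paths. So for $\hat\mu$-almost every $x$, the point $\pi(x)$ lies in the letter $x_0$, and $T_0\pi(x)$ is the point associated with the shifted sequence. The same holds at all times. Thus $\pi(x)$ has a full orbit with itinerary $x$, and $\mu=(\mu_\omega)$ is an invariant measure.

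\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{m.unique}]
First consider invariant measures $\zeta$ which give no mass to $\{r=0\}$. We identify points with their itineraries. By Lemma~\ref{l.cells}(c) the letters form a generator relative to $\Omega$. So (see~\cite{KL})
\begin{equation}\label{e.entropy}
h(\zeta)=\lim_k\frac1kH_\zeta(x_0\dots x_{k-1}\mid\omega)=\frac1nH_\zeta(x_0\dots x_{n-1}\mid\omega,p)
\end{equation}
for every $n$, where $p=(x_j)_{j<0}$ is the past. Thus $h(\zeta)\le h$. By \eqref{e.gibbs} and Fatou's lemma, $h(\mu)=h$.

Suppose $h(\zeta)=h$. By ergodic decomposition we may assume that $\zeta$ is ergodic for the skew product. Let $\Fol(p)$ be the intersection of the sets $\Fol(u)$ over the finite suffixes $u$ of $p$, and put $q(\omega,p)=\nu_0(\Fol(p))$. By \eqref{e.conf},
\begin{equation}\label{e.q}
\lambda_0\,q(\omega,p)=\sum_aq(\sigma\omega,pa).
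\end{equation}

We claim that $q>0$ almost everywhere. Call $p$ long if all its finite suffixes are right-long. A past which is not long can be followed by at most $\Delta_{0,n_0}(\delta)$ words of length $n_0$. If almost no past were long, \eqref{e.entropy} and \eqref{e.delta} would give $h(\zeta)<\beta$. So, by ergodicity, almost every sequence has a long past at some positive time. The inclusion \eqref{e.cover} also holds for long pasts, again because there are finitely many $z$. With \eqref{e.Gamma}, it gives $q>0$ at that time. Then \eqref{e.q} gives $q>0$ at time $0$.

So $P(a\mid\omega,p)=q(\sigma\omega,pa)/(\lambda_0q(\omega,p))$ is a probability on letters. The increment of $\log q$ is at most $\log L$, so its integral is zero by Lemma~\ref{l.erg}(a) applied to the skew product. By \eqref{e.lambda},
$$\int-\log P(x_0\mid\omega,p)\,d\zeta=h=H_\zeta(x_0\mid\omega,p).$$
This is the case of equality in Jensen's inequality. So $P$ is the conditional law of $x_0$ under $\zeta$. By iteration, the conditional law of the whole future is $\nu_0(\,\cdot\mid\Fol(p))$.

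Hence the marginal of $\zeta_\omega$ on $X_0$ is absolutely continuous with respect to $\nu_0$, as is that of $\hat\mu_\omega$. Let $D(\omega)$ be the total variation distance between these marginals. By invariance and \eqref{e.exact}, $D(\sigma^t\omega)\to0$ almost surely. So $D=0$, and $\zeta=\mu$ by invariance.

Finally, let $\zeta$ be any invariant measure. Move the origin of $r$ on each scatterer so that $\zeta$ gives no mass to the new marks; only countably many positions are excluded. By Lemma~\ref{l.null}, $\mu$ gives no mass to the new marks, and the measure built from the new marks gives none to the old ones. By what we have proved, these two measures have equal entropy and coincide. So $h(\zeta)\le h(\mu)$, with equality only if $\zeta=\mu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{m.decay}]
Assume $\phi$ and $\psi$ have norm one, and let $k=\lfloor n/3\rfloor$. By Lemma~\ref{l.cells}(c), up to errors $C\theta^{\gamma k}$ we may replace $\psi$ by a function of the letters in $[-k,k)$, and $\phi\circ T_{0,n}$ by a function of the letters in $[n-k,n+k)$. By \eqref{e.mixing} and Proposition~\ref{p.contract}, the correlation of these two functions is at most $e^{-\alpha n/3+o(n)}$. Any $\rho<1$ with $\rho>\max\{\theta^{\gamma/3},e^{-\alpha/3}\}$ works.
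\end{proof}

\section{Mixing of arbitrary sequences}\label{s.mix}

Here we prove Theorem~\ref{m.mix}, using only Subsection~\ref{ss.hyp}. By \eqref{e.diam}, the first image of $W$ contains a compact unstable curve of diameter at least $\delta/(2C_0L)$. The same holds for $V$ in reversed time. After decreasing $\delta$ we may therefore assume that $W$ is unstable and $V$ is stable.

\subsection{Local leaves}

Extend the sequence of tables to all $t\ge0$ and write $x_t=T_{0,t}x$. Call $x$ \emph{regular} if all $x_t$ are defined; almost every point is regular. Put $S_0=M\setminus U_0$, and $S_t=M\setminus(U_t\cap U'_{t-1})$ for $t>0$. By Proposition~\ref{p.domains}(a) and the invariance of $\Leb$,
\begin{equation}\label{e.area}
\Leb\{x:d(x_t,S_t)\le\vep\}\le C\vep .
\end{equation}
A curve has \emph{radius $\vep$} at one of its points if it reaches distance $\vep$ from that point on both sides. We always take $\vep\le1/C_0$. There is $c_1>0$ such that a stable and an unstable curve cross whenever they have radius $\vep$ at points within $c_1\vep$ of each other. Define three sets of regular points:
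\begin{itemize}
\item $x\in G_t(\vep)$ if $d(x_j,S_j)>C_0\vep\theta^{j-t}$ for all $j\ge t$;
\item $x\in A_k$ if some regular $y\in W$ has $d(x_j,y_j)\le\theta^{j-k}$ for all $j\ge k$;
\item $x\in P_t(\vep)$ if $x_t$ is within $\theta^{t/2}$ of a point at which a curve of $T_{0,t}W$ has radius $\vep$.
\end{itemize}
By \eqref{e.area}, $\Leb G_t(\vep)\ge1-C\vep$. The sets $A_k$ increase with $k$. They are analytic, hence measurable.

\begin{lemma}\label{l.leaf}
Let $x\in G_t(\vep)$. If $x_t$ is within $c_1\vep$ of a point at which a curve of $T_{0,t}W$ has radius $\vep$, then $x\in A_t$.
\end{lemma}

\begin{proof}
For $n>t$, pull back to time $t$ the segment of slope $-1$ through $x_n$, and take the maximal arc through $x_t$. As long as a half of this arc has diameter at most $\vep$, its image at time $j\le n$ stays within $C_0\vep\theta^{j-t}$ of $x_j$. So it stays away from $S_j$ and can be prolonged. Hence the arc has radius $\vep$ at $x_t$.

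Letting $n\to\infty$ along a subsequence gives a stable curve of radius $\vep$ at $x_t$ whose image at every time $j\ge t$ is defined and lies within $C_0\vep\theta^{j-t}$ of $x_j$. This curve crosses $T_{0,t}W$.
\end{proof}

\begin{lemma}\label{l.pieces}
For $t\ge4k$,
$$\Leb(A_k\setminus P_t(\vep))\le C\big(\vep+\theta^k+L^{2k}\theta^{t-2k}\big).$$
\end{lemma}

\begin{proof}
Let $x\in A_k\setminus P_t(\vep)$, and let $y\in W$ be as in the definition of $A_k$. The point $y$ divides into two halves the maximal arc of $W$ around it on which $T_{0,t}$ is defined. One half $\gamma$ has $\diam T_{0,t}\gamma\le\vep$. By \eqref{e.diam}, for $k\le j\le t$ the curve $T_{0,j}\gamma$ lies within
$$\rho_j=\theta^{j-k}+C_0\vep\theta^{t-j}$$
of $x_j$. Let $z$ be the far end of $\gamma$.

If $z_j\in S_j$ for some $2k\le j<t$, then $d(x_j,S_j)\le\rho_j$. By \eqref{e.area} such $x$ have measure at most $C(\theta^k+\vep)$.

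Otherwise $z$ is an end of one of the at most $L^{2k}$ maximal arcs of $W$ on which $T_{0,2k}$ is defined. Put $j=\lfloor t/2\rfloor$. The map $T_{0,j}$ has a one-sided limit along $W$ at each of these ends, and $x_j$ is within $\rho_j\le C\theta^{t/2-k}$ of one of the limits. This gives the last term.
\end{proof}

\subsection{Saturation}

\begin{proposition}\label{p.sat}
We have $\Leb A_k\to1$ as $k\to\infty$, uniformly over sequences in $\cQ$ and unstable curves $W$ of diameter at least $\delta$.
\end{proposition}

\begin{proof}
Suppose not. A diagonal argument gives sequences $(Q^i_t)_t$ and curves $W^i$ such that $a_k=\lim_i\Leb A^i_k$ exists for each $k$ and $a=\lim_ka_k<1$. We show that $a>0$, and then that $a\in\{0,1\}$.

\emph{Step 1: $a>0$.} We may assume that $Q^i_t\to Q_t$ for each $t$, and that $W^i$ converges to an unstable curve $W$. Put $b=\int_W\cos\vf\,|dr|>0$, and let $J$ be large. For the limit tables, $T_{0,J+1}$ is defined at all but finitely many points of $W$. Choose a finite union $W'$ of compact subarcs which avoids these points and the ends of $W$, and which carries at least half of $b$.

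Take $\vep$ small and then $i$ large. Consider the points over the $r$-projection of $W'$ whose vertical distance to $W^i$ is at most $c_1\vep$. They have measure at least $cb\vep$, with $c$ independent of $J$. By compactness, they satisfy the inequalities defining $G^i_0(\vep)$ for $j\le J$. The inequalities for $j>J$ fail on a set of measure at most $C\theta^J\vep$. If $C\theta^J<cb/2$, Lemma~\ref{l.leaf} gives $a_0\ge cb\vep/2$.

\emph{Step 2: invariant sets of bounded perimeter.} For each $k$ choose $t(k)\ge8k$ so that the last term in Lemma~\ref{l.pieces} is at most $\theta^k$ for $t\ge t(k)/2$. Then choose $i=i(k)$ so large that $\Leb A^i_k$ and $\Leb A^i_{2t(k)}$ both tend to $a$. We drop the index $i$. For $|s|\le t(k)/2$ put $t=t(k)+s$ and $E^k_s=T_{0,t}A_k$.

Let $v\in\mathbb R^2$ be small and nonzero, and let $\vep=2|v|/c_1$. Suppose that $x_t\in E^k_s$, and that $x'_t=x_t+v$ lies in the same rectangle and outside $E^k_s$. For large $k$, Lemma~\ref{l.leaf} leaves three possibilities:
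$$x\in A_k\setminus P_t(\vep),\qquad x'\notin G_t(\vep),\qquad x'\in A_{2t(k)}\setminus A_k .$$
Translation by $v$ changes the measure of a set by at most $C|v|$. Using both $v$ and $-v$, we get for each fixed $s$
\begin{equation}\label{e.BV}
\limsup_{k\to\infty}\int|1_{E^k_s}(z+v)-1_{E^k_s}(z)|\,d\Leb(z)\le C|v| .
\end{equation}
The integral is over those $z$ for which $z+v$ is in the same rectangle.

Comparison with mollifications shows that $(1_{E^k_s})_k$ is precompact in $L^1$. Pass to a subsequence along which, for all $s\in\mathbb Z$, the sets $E^k_s$ converge to a set $E_s$ and the tables at time $t(k)+s$ converge in $\cQ$. Write $T_s$ for the limit maps. Then $\Leb E_s=a$, and $T_sE_s=E_{s+1}$ up to null sets. By \eqref{e.BV}, $E_s$ has locally finite perimeter in $\inte M$, and its essential boundary satisfies
\begin{equation}\label{e.per}
\int_{\partial^*E_s}\cos\vf\,d\mathcal H^1\le C\qquad\text{for all }s\in\mathbb Z .
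\end{equation}
Here we use the theorems of De Giorgi and Federer \cite[Theorems 3.59 and 3.61]{AFP}: the essential boundary of such a set is countably rectifiable, and the perimeter measure is the length $\mathcal H^1$ on it.

\emph{Step 3: the perimeter vanishes.} Let $\Sigma$ be the part of $\partial^*E_s$ where the tangent has $dr\,d\vf\ge0$. It meets each stable $C^1$ curve in a set of length zero. So $T_s$ is defined at almost every point of $\Sigma$. A diffeomorphism preserves essential boundaries, so the image lies in $\partial^*E_{s+1}$. Its tangents again have $dr\,d\vf\ge0$.

Iterating, \eqref{e.exp}, \eqref{e.per} and injectivity give $c\theta^{-n}\mathcal H^1(\Sigma)\le C$ for all $n$. So $\mathcal H^1(\Sigma)=0$. The inverse maps treat the rest of the boundary. Hence each $E_s$ is, up to a null set, a union of rectangles. Let $I_s\subset\{1,\dots,d\}$ be their indices.

\emph{Step 4: $I_0$ is trivial.} Join $i$ and $j$ if the table of $T_0$ has a free flight between these scatterers which is transversal at both ends. Such flights form open sets, so in that case $i\in I_0$ if and only if $j\in I_1$. Membership in $I_0$ is therefore constant along walks of even length.

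The graph is connected, because a shortest segment between two complementary classes of scatterers is such a flight. It also has a closed walk of length three. Indeed, a largest open disc in the plane which misses the scatterers touches at least three of them, since otherwise strict convexity would let us move and enlarge it. The chords between the points of contact are transversal free flights.

So any two vertices are joined by a walk of even length. Hence $a\in\{0,1\}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{m.mix}]
By Proposition~\ref{p.sat} and Lemma~\ref{l.pieces}, there are $\vep$ and $t_0$, depending only on $\cQ$ and $\delta$, such that $\Leb P_t(\vep)>1/2$ for $t\ge t_0$. Take $t=\lfloor n/2\rfloor$, and apply the same statement to $V$ in reversed time.

For large $n$, the two resulting sets of measure $>1/2$ at time $t$ intersect. So a curve of $T_{0,t}W$ and a curve of $T_{t,n}^{-1}V$ have radius $\vep$ at points within $2\theta^{t/2}$ of each other. Once $2\theta^{t/2}\le c_1\vep$, these curves cross. A crossing point gives the required orbit.
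\end{proof}

\end{document}
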